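\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathcal{F}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\cp}{\mathsf{cap}}
\newcommand{\cl}{\mathsf{cl}}
\newcommand{\folio}{\mathsf{folio}}
\newcommand{\dist}{\mathsf{dist}}
\newcommand{\var}{\mathsf{var}}
\newcommand{\tail}{\mathsf{tail}}
\newcommand{\FID}{\textsc{$\F$-Immersion Deletion}}

\title{Polynomial kernelization for edge deletion\\ to every immersion-closed graph class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
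\maketitle

\begin{abstract}
\noindent Fix a finite family of graphs $\F$. In \FID{} we ask whether $k$ edge deletions suffice to destroy all immersions of members of $\F$ in a given graph. Giannopoulou, Pilipczuk, Raymond, Thilikos, and Wrochna found a linear kernel for families of connected graphs with a planar subcubic member, and asked about polynomial kernels for families with no such member. We prove that for \emph{every} finite $\F$ the problem admits:
\begin{itemize}
\item a randomized polynomial-time compression to an annotated instance of size $k^{\Oh(1)}$;
\item a randomized polynomial kernel whenever it is NP-hard, for instance for $\F=\{K_t\}$, $t\ge5$; and
\item a randomized algorithm with running time $2^{\Oh(k\log k)}$ plus a polynomial in the input size.
\end{itemize}
The proof has two main parts. A rerouting argument shows that minimum solutions obey a cut inequality that makes no reference to $\F$. An algebraic test, based on noncommutative rank, then uses this inequality to find a region that some minimum solution avoids.
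\end{abstract}

\section{Introduction}

\paragraph*{On the \textsc{$\F$-Minor Deletion} problem.}
In this problem one deletes at most $k$ vertices so that no member of $\F$ remains as a minor. Fomin et al.~\cite{FLMS} gave a polynomial kernel when $\F$ contains a planar graph. Their method needs the target class to have bounded treewidth. For \textsc{Vertex Planarization}, Jansen and W{\l}odarczyk~\cite{JW} obtained an approximate kernel of polynomial size. Recent papers~\cite{SW,GGH} list the exact question for nonplanar families as open.

\paragraph*{Immersion problems.}
The counterpart for edges is \FID: delete at most $k$ edges so that no member of $\F$ remains as a (weak) immersion. Every immersion-closed class is described by a finite $\F$~\cite{GM23}, and the problem is fixed-parameter tractable by a nonconstructive argument~\cite{GM23,GKMW}. Giannopoulou et al.~\cite{GPRTW} gave a linear kernel when all members of $\F$ are connected and one is planar and subcubic. The latter assumption bounds the tree-cut width of the target class~\cite{Wollan}. They named polynomial kernels without it as a major challenge. Already $\F=\{K_5\}$ is outside the scope of their theorem.

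Two difficulties appear when the assumption is dropped. One is topology: making a subcubic graph embeddable in a fixed surface becomes a special case. The other is that a solution may separate many highly connected regions at once. Indeed, \textsc{Edge Multiway Cut} with any number of terminals reduces to the case $\F=\{K_5\}$ (Proposition~\ref{prop:hard}). The cut-covering technique of Kratsch and Wahlstr\"om~\cite{KW} gives polynomial kernels for that problem when the number of terminals is fixed. In general the published bounds are quasi-polynomial~\cite{Wahl}, the best being $k^{\Oh(\log k)}$, due to Eiben, Sharma, and Wahlstr\"om~\cite{ESW}.

\paragraph*{Our results.}
In the \emph{annotated} version of the problem, some edges are undeletable, and only specified \emph{marked} vertices may be branch vertices of immersions. This version is in NP by the disjoint paths algorithm~\cite{GM13}. We write $|G|$ and $\|G\|$ for the numbers of vertices and edges of $G$.

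\begin{theorem}[Polynomial compression]\label{thm:main}
For every finite family $\F$ there is a randomized polynomial-time algorithm that transforms an instance $(G,k)$ of \FID{} into an annotated instance $(G',k)$ with $|G'|+\|G'\|\le k^{\Oh(1)}$. A NO-instance always yields a NO-instance. A YES-instance yields a YES-instance with probability at least $1-2^{-|G|}$.
\end{theorem}

\begin{corollary}[Polynomial kernelization]\label{cor:main}
For every finite $\F$, \FID{} has a randomized algorithm with running time $2^{\Oh(k\log k)}+(|G|+\|G\|)^{\Oh(1)}$. If the problem is NP-hard, then it has a randomized polynomial kernel. In particular, this holds for $\F=\{K_t\}$ with $t\ge5$.
\end{corollary}

Problems in P have trivial kernels. So the annotation is needed only if, for some $\F$, the problem is neither in P nor NP-hard. All constants and exponents depend on $\F$, and we do not claim that they can be computed from~$\F$.

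\paragraph*{Our techniques.}
We first delete irrelevant edges until the carving width is polynomial in $k$, following the flat wall and clique dichotomy of Robertson and Seymour~\cite{GM13}. If the graph is still large, then either protrusion replacement applies as in~\cite{GPRTW}, or we find a region with a small boundary that contains many \emph{cores}. A core can imitate any part of an immersion model that lies in the region and is attached by few edges. We prove that a group of well-connected cores can absorb its surroundings: deleted edges may be pushed outwards without creating an immersion.

It remains to find a core that gets absorbed, without knowing the solution. As in~\cite{KW,Wahl}, we look for a linear dependency among tensors. Those arguments spend one tensor factor on each large part of the solution. We use a single determinant of constant size that vanishes on all the groups at once. Its analysis leads to a cut problem in which vertices are labelled by subspaces.

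\paragraph*{Application: immersion-closed parameters.}
Let $\mathbf p$ be an immersion-closed parameter and $r$ a constant. By~\cite{GM23}, our results apply to the problem of deleting $k$ edges to achieve $\mathbf p\le r$. The corresponding corollary in~\cite{GPRTW} requires $\mathbf p$ to be large on walls and closed under disjoint union. We need neither condition.

\paragraph*{Organization of the paper.}
Section~\ref{sec:prelim} fixes notation, and Section~\ref{sec:reroute} develops the rerouting tools. Section~\ref{sec:width} bounds the width. Section~\ref{sec:cores} finds cores, and Section~\ref{sec:test} finds one that can be avoided. We assemble the kernel in Section~\ref{sec:kernel} and list open questions in Section~\ref{sec:conc}.

\section{Preliminaries}\label{sec:prelim}

Throughout, $h\ge1$ bounds the numbers of vertices and of edges of each member of $\F$. We assume $1\le k\le\|G\|$.

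\paragraph*{Graphs and cuts.}
Graphs may have parallel edges, and loops are discarded. For a vertex set $S$, let $E[S]$ be the set of edges inside $S$, let $\delta(S)$ be the set of edges leaving $S$, and put $E^+(S)=E[S]\cup\delta(S)$. An edge set \emph{avoids} $S$ if it is disjoint from $E[S]$. The \emph{capacity} of $S$ is $\cp(S)=|\delta(S)|$. Every cut function $c$ is submodular, is posimodular, meaning $c(A\setminus B)+c(B\setminus A)\le c(A)+c(B)$, and satisfies
\begin{equation}\label{eq:triple}
c(A_1\cap A_2\cap A_3)+\sum_{i=1}^3c\Big(A_i\setminus\bigcup_{j\ne i}A_j\Big)\le\sum_{i=1}^3c(A_i).
\end{equation}
All three facts are checked edge by edge. A set of edges is \emph{linked} to a vertex set $K$ if its members are the first edges of edge-disjoint paths ending in $K$.

\begin{lemma}\label{lem:GH}
Suppose that $s$ vertices can be pairwise separated by cuts with fewer than $r$ edges. Then the graph has a partition into $s$ parts, one containing each of them, with fewer than $rs$ edges between parts. Vertices joined by $r$ edge-disjoint paths lie in the same part.
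\end{lemma}
\begin{proof}
While a part contains two of the vertices, split it along such a cut.
\end{proof}

A \emph{carving decomposition} is a subcubic tree whose leaves are the vertices of $G$. Each tree edge defines a cut of $G$, and the \emph{width} is the largest size of these cuts.

\paragraph*{Well-linked sets.}
A set $S$ is \emph{$\lambda$-well-linked} if $G[S]$ is connected and, for each $A\subseteq S$, the number of edges between $A$ and $S\setminus A$ is at least
\[\min\{\lambda,\ |\delta(A)\cap\delta(S)|,\ |\delta(S\setminus A)\cap\delta(S)|\}.\]
By Menger's theorem, the inequality says that any two disjoint subsets of $\delta(S)$ of equal size at most $\lambda$ are joined by edge-disjoint paths through $S$. It also shows that a cut with fewer than $\lambda$ edges can be changed, without growing, so that $S$ lies on one side. This gives the following.

\begin{lemma}\label{lem:contract}
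Consider a subgraph that contains all edges inside some disjoint $\lambda$-well-linked sets. A flow of value at most $\lambda$, with sources and sinks outside these sets, exists in the subgraph if it exists after the sets are contracted.
\end{lemma}

\paragraph*{Immersions.}
Our graphs have marked vertices. A \emph{model} of a graph $J$ maps its vertices to distinct marked \emph{branch vertices}, and its edges to edge-disjoint trails with the corresponding ends. We also view a model as a subdivision of $J$ mapped to $G$, injectively on edges. The vertices of this subdivision are its \emph{nodes}. A \emph{solution} is an edge set meeting every model of every member of $\F$.

Replace each vertex $v$ of the input by a path on $\max(1,\deg v)$ vertices whose edges have multiplicity $k+h$. Attach each original edge at its own vertex of the path, and mark one vertex of the path. After $k$ deletions every bundle still has $h$ edges, so the new instance is equivalent. From now on the maximum degree is at most $\Delta=2(k+h)+1$.

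\paragraph*{Folios.}
A \emph{pattern} has $p$ numbered roots of degree one, at most $h$ other vertices, and at most $h+p$ edges. Let $u$ be a tuple of $p$ distinct edges of $\delta(S)$, attached to $G[S]$ as pendant edges. Then $\folio(S,u)$ is the set of patterns that have a model in this graph with the $i$th root at the free end of $u_i$. Its size does not depend on the order of $u$. For bounded $p$ it has bounded size and is computable in polynomial time~\cite{GM13}. If $K\subseteq S$, and edge-disjoint trails through $S\setminus K$ join each $u_i$ to an edge $v_i\in\delta(K)$, then
\begin{equation}\label{eq:folio}
\folio(K,v)\subseteq\folio(S,u).
\end{equation}

\section{Rerouting models}\label{sec:reroute}

\subsection{Omitting an edge}

An edge set $U$ is \emph{interlinked} if, for all $U_1,U_2\subseteq U$ of equal size $r$, deleting fewer than $r$ edges leaves a component containing an edge of $U_1$ and an edge of $U_2$. For example, a set of at most $\lambda$ edges that is linked to a $\lambda$-well-linked set from outside is interlinked.

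We use two results. A \emph{linkage} is a union of vertex-disjoint paths. It is \emph{vital} if it spans the graph and no other linkage joins the same pairs of ends.

\begin{theorem}[\cite{GM21}]\label{thm:vital}
A graph with a vital linkage of at most $h$ paths has treewidth at most some $\omega=\omega(h)$.
\end{theorem}

\begin{theorem}[\cite{MSW}]\label{thm:rooted}
For every $g$ there is $\theta$ with the following property. Let $\mathcal T$ be a tangle of order $\theta$. Let $Z$ be a set of $g$ vertices that is not contained in the small side of any separation in $\mathcal T$ of order less than $g$. Then there is a $g\times g$ grid minor in which each branch set of the first row contains a vertex of $Z$.
\end{theorem}

The extremal choice in the next proof is the one used for combing linkages, see~\cite{GST}.

\begin{lemma}\label{lem:omit}
There is a constant $f$ with the following property. Suppose a graph has a model with at most $h$ trails and an interlinked set $U$ of $f$ edges. Then it has a model of the same graph, with the same branch vertices, that consists of paths and omits an edge of $U$.
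\end{lemma}
\begin{proof}
Add a pendant edge at each end of each trail and pass to the line graph. The model becomes a linkage. Suppose that every linkage with the same pairs of ends contains $U$.

A separation of order $s$ has at most $s$ vertices of $U$ on one of its sides. So for large $f$ the set $U$ defines a tangle to which Theorem~\ref{thm:rooted} applies with $Z\subseteq U$. Put $p=2\omega+2$. Cut the grid minor into many disjoint connected strips $C_1,C_2,\dots$, each with more than $p$ rows and with $p(2p+3)$ columns. Every column contains a vertex of $U$.

Choose the linkage $M$ with as few edges outside the strips as possible. In $M\cup\bigcup C_j$, contract the edges of $M$ that lie in strips. Then contract strip edges with exactly one end on $M$, until $M$ is spanning. Any linkage with the same ends in the resulting minor lifts to the original graph. By minimality it uses all the remaining edges of $M$. Thus $M$ has become vital, and the minor has a tree decomposition of width $\omega$ over a subcubic tree.

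Each strip occupies a subtree, and each tree node lies in at most $\omega+1$ of these subtrees. Hence many of them are disjoint. Choose a node in each. As the tree is subcubic, it has a path onto which many chosen nodes project injectively. Keep either the subtrees that meet this path or those that do not. We get many strips with disjoint projections. Number the path, and give each vertex of $M$ a \emph{position}: the projection of some bag containing its image. For every threshold $a$, at most $p$ edges of $M$ join a position $\le a$ to a position $>a$.

A \emph{passage} of a range $(a,b]$ is a subpath of $M$ from a position $\le a$ to a position $>b$ with interior in the range. There are at most $p$ passages. By Ramsey's theorem we can choose many thresholds $a_0<\dots<a_s$ such that:
\begin{itemize}
\item all ranges $(a_i,a_j]$ have equally many passages;
\item each range $(a_i,a_{i+1}]$ contains a strip, renamed $C_i$; and
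\item no end of $M$ lies in $(a_0,a_s]$.
\end{itemize}
Call the passages of $(a_0,a_s]$ \emph{strands}. Each strand contains exactly one passage of each smaller range, and these are all the passages. Two facts follow. First, every vertex of $M$ in $(a_1,a_{s-1}]$ lies on a strand. Second, a strand visits all its vertices in $(a_i,a_{i+1}]$ before any vertex beyond $a_{i+2}$. After subdividing edges if necessary, we can therefore cut the interior of each strand into consecutive nonempty pieces, indexed by the odd $i\le s-2$, so that $M\cap C_i$ lies in the pieces with index $i$.

Fix $i$, and let $L_i$ be the union of $C_i$ and these pieces. Some piece contains $2p+3$ vertices of $U$ from different columns of $C_i$. Let $u$ be the middle one. We claim that $L_i-u$ has disjoint paths from all the first vertices of the pieces to all their last vertices. Otherwise these are separated in $L_i$ by a set that contains $u$ and has exactly one vertex on each piece. This set misses a row, the column of one of the $p+1$ vertices before $u$, and the column of one of the $p+1$ vertices after $u$. These bypass $u$, a contradiction.

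The new paths in $L_i$ induce a permutation of the strands. For large $s$, two prefix products of these permutations coincide, so the product over some interval of indices is the identity. Use the new paths in that interval. The resulting linkage has the same pairs of ends and omits a vertex of $U$.
\end{proof}

We fix this $f$, and put $R=2h+4f$ and $\lambda=2R$. From now on \emph{well-linked} means $\lambda$-well-linked.

\subsection{Frames and cores}

\begin{definition}
A \emph{frame} is a pair $(C,B)$ of vertex sets with $B\subseteq C$ and $\delta(B)\cap\delta(C)=\emptyset$, together with the following structure.
\begin{itemize}
\item The set $C\setminus B$ is divided into one or two \emph{sides}, with no edges between them.
\item Each side contains $2f$ disjoint connected sets, its \emph{layers}. Every path crossing the side from $\delta(C)$ to $\delta(B)$ meets all its layers.
\item There are $f+1$ edge-disjoint \emph{rails}. With one side, these are paths through $C$ from $\delta(C)$ to $B$. With two sides, they run through $C$ from $\delta(C)$ on one side to $\delta(C)$ on the other.
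\end{itemize}
With one side, every $K\subseteq B$ is \emph{central}, and $C\setminus K$ is its only \emph{half}. With two sides, $K\subseteq B$ is central if $C\setminus K$ is divided into two halves, each containing one side, with no edges between them.

For central $K$, a tuple $v$ of edges of $\delta(K)$ is \emph{rich} if some tuple $u$ of edges of $\delta(C)$ is linked to $B$ through $C$, has as many edges at each half as $v$, and satisfies $|\folio(C,u)|\le|\folio(K,v)|$. A \emph{core} is a central well-linked set for which all tuples of at most $f$ edges are rich.
\end{definition}

Let $P$ be a set of nodes of a model. The \emph{ends} of $P$ are the edges of the subdivision that leave $P$. The \emph{rest} consists of the nodes outside $P$ and the edges not inside $P$.

\begin{lemma}\label{lem:replace}
Let $K$ be central in a frame $(C,B)$, and let $M$ be a model of a member of $\F$. Let $P$ be a set of nodes mapped into $B$ that includes all nodes mapped into $K$ and has at most $f$ ends. Suppose that every subset of the ends can be prolonged, on the side of $P$, by edge-disjoint trails in $G[B]$ that use no edge of the rest and stop on first entering $K$, through a rich tuple. Then the same graph has a model made of parts of the rest, the whole trails of one such family, and edges of $G[K]$.
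\end{lemma}
\begin{proof}
Form a graph $\Gamma$ from $G-B$ and the subdivision by identifying each node mapped outside $B$ with its image. Let $A\supseteq P$ be an inclusion-minimal set defining a minimum cut of $\Gamma$ between $P$ and $V(G)\setminus C$. This cut has at most $f$ edges, and every vertex of $A$ is joined to $P$ inside $A$. Because of the rails, $A$ contains no layer. So it meets at most $f$ layers. Call the other layers \emph{clean}.

Choose $P\subseteq A'\subseteq A$ so that the set $u'$ of edges of $M$ leaving $A'$ is smallest. By Menger's theorem, $M$ has edge-disjoint paths from $P$ to $\delta_\Gamma(A)$, one through each edge of $u'$. As $A$ defines a minimum cut, they extend through $\Gamma-A$ to $\delta(C)$. Call the extended paths \emph{legs}. We take them to meet $P$ only at the start, so each stays in one half. Prolong the ends used by the legs to a rich tuple $v$, and let $u$ witness that $v$ is rich.

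We redirect the legs so that they finish in $u$. After leaving $A$, each leg meets all clean layers of its side. So does each path linking $u$ to $B$, before it first reaches $A\cup B$, because from a vertex of $A$ it could continue to $\delta(B)$ inside $A$. If a side has $p$ legs, then fewer than $p$ edges miss one of these legs, one of these paths, and a clean layer. Menger's theorem gives the redirection in $\Gamma-A$, separately in each half.

The part of $M$ inside $A'$ is a model of a pattern $J$ with roots at $u'$. Order $u$ and $v$ according to the legs. The outer parts of the legs show that $J\in\folio(C,u)$. The legs and their prolongations join $u$ to $v$ through $C\setminus K$. By~\eqref{eq:folio} and richness, $\folio(K,v)=\folio(C,u)$. So $J$ has a model in $K$ rooted at $v$. Connect it to the part of $M$ outside $A'$ by the prolongations and the inner parts of the legs.
\end{proof}

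\subsection{Absorption}

The next lemma is our exchange argument. The paths connecting the cores in it may leave $S$, and the exchange may destroy them.

\begin{lemma}[Absorption]\label{lem:absorb}
Let $(C,B)$ be a frame, $X$ a solution, and $S\subseteq B$. Let $\mathcal K$ be a family of disjoint well-linked subsets of $S$, all avoided by $X$. Let $\mathcal Z\subseteq\mathcal K$ be a nonempty family of cores, pairwise joined by $R$ edge-disjoint paths in $G[B]-X$. Suppose that $U\subseteq\delta(S)\setminus X$ is linked to $\bigcup\mathcal Z$ in $G[S]-X$ after the members of $\mathcal K$ are contracted. Then
\[X'=(X\setminus E[S])\cup(\delta(S)\setminus U)\]
is a solution.
\end{lemma}
\begin{proof}
Suppose $G-X'$ has a model of a member of $\F$. For each of its branch vertices in $B\setminus S$, create a new vertex outside $B$, and move there the first edges of the trails that start at it. Call the resulting graph $G^\circ$. At most $2h$ edges have left $G[B]$, none of them from $E[S]$. We consider models of the same graph in $G^\circ$ with these branch vertices. Each maps back to a model in $G$.

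The \emph{terminals} of a model are its edges in $\delta(B)$. Its \emph{segments} are the maximal subtrails inside $B$. A \emph{state} is a model whose segments are labelled \emph{old} or \emph{free} so that the following hold. A terminal has the label of its segment.
\begin{enumerate}[(i)]
\item Old segments are disjoint from $S$. Edges of the model outside free segments are not in $X$.
\item The free terminals are linked to $\bigcup\mathcal Z$ in the graph $N$ obtained from $G^\circ[B]-X$ by deleting the edges of old segments and contracting the members of $\mathcal K$.
\end{enumerate}
The given model becomes a state if the segments meeting $S$ are labelled free. Indeed, from a free terminal we follow the model until it enters $S$, necessarily by an edge of $U$, and then use the assumed linkage. Choose a state with the fewest terminals and, subject to this, the fewest old segments.

Let $\Gamma$ consist of the part of the model outside $B$, the terminals, the graph $G^\circ[B]$ without the old edges, and a private path in place of each old segment, joining its two terminals.

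\begin{claim}\label{cl:one}
No $f$ free terminals are linked in $N$ to a single core of $\mathcal Z$.
\end{claim}
\begin{proof}
Otherwise they are interlinked in $\Gamma$, by Lemma~\ref{lem:contract}. Lemma~\ref{lem:omit} gives a model with a proper subset of the terminals. It uses each private path entirely or not at all, so it is again a state.
\end{proof}

\begin{claim}\label{cl:two}
Any two cores $K,K'\in\mathcal Z$ are joined by $f$ edge-disjoint paths in $N$.
\end{claim}
\begin{proof}
There are $R-2h=4f$ such paths in $G^\circ[B]-X$. If the claim fails, at least $3f$ of them use an old edge. Follow each of these from $K$ and stop just before its first old edge. Call the resulting paths \emph{arms}. Each has a \emph{tip} on an old segment.

By Claim~\ref{cl:one}, some set of fewer than $f$ edges, possibly including terminals, separates the free terminals from $K$ in $N$. Keep $2f$ arms that miss this set. Fewer than $f$ paths of the linkage in (ii) meet the set, and the others are disjoint from the kept arms. In the union of the former paths and the arms, augment the flow given by those paths to value $2f$, using the tips as additional sources. We obtain $f$ tips which, together with all free terminals, have edge-disjoint paths to $\bigcup\mathcal Z$ in $N$.

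If two of these tips lie on one old segment, label it free. Its two terminals reach the two tips along edge-disjoint parts of the segment, so (ii) still holds. This contradicts the choice of the state.

So the tips lie on $f$ different old segments. In $\Gamma$, join each tip by a new edge to its copy on the private path. Take one terminal from each of these segments. The arms link these terminals to $K$, so Lemma~\ref{lem:omit} gives a model that omits one of them. Contracting the new edges maps it to $G^\circ$. A private path is now used entirely, or not at all, or only from one terminal up to the new edge. Keep the segments of the first kind old, and label all other segments free. In the third case the new free terminal is linked through the tip. We have a state with fewer terminals, a contradiction.
\end{proof}

Fix $K\in\mathcal Z$. By (ii), Claim~\ref{cl:two}, and Menger's theorem, every set of at most $f$ free terminals is linked to $K$ in $N$. By Claim~\ref{cl:one} there are fewer than $f$ free terminals. By Lemma~\ref{lem:contract} they are linked to $K$ without the contractions too. Apply Lemma~\ref{lem:replace} in $G$, with $P$ consisting of the nodes of free segments and the branch vertices in $S$. It gives a model in $G-X$, a contradiction.
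\end{proof}

\section{Bounding the width}\label{sec:width}

An \emph{$r$-patch} is a family of disjoint connected sets $P_{ij}$, $1\le i,j\le r$, called \emph{cells}, with two properties. Cells that are horizontal or vertical neighbours are joined by an edge. Every edge leaving a cell $P_{ij}$ with $1<i,j<r$ ends in a cell $P_{i'j'}$ with $|i-i'|,|j-j'|\le1$.

\begin{theorem}[see \cite{CC,KTW}]\label{thm:flat}
Given a graph of maximum degree $\Delta$ and integers $t,r$, one can find in randomized polynomial time a carving decomposition of width $(\Delta tr)^{\Oh(1)}$, a $K_t$-minor, or an $r$-patch.
\end{theorem}
\begin{proof}
A tree decomposition of width $w$ yields a carving decomposition of width $\Oh(\Delta w)$. So treewidth approximation~\cite{FHL} and the polynomial grid theorem~\cite{CC} give the first outcome or a large wall. From the wall, the algorithm of~\cite{KTW} finds a $K_t$-minor, or a set $A$ of $\Oh(t^{24})$ vertices and a subwall that is flat in $G-A$, with polynomial loss in size. Away from the perimeter of a flat wall, the attachments of each bridge lie on one brick. Divide the subwall into a grid of connected blocks, each a few bricks across, and add the interior of each bridge to a block where it attaches. Finally pass to an inner square of blocks containing none of the at most $\Delta|A|$ neighbours of $A$.
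\end{proof}

An edge $e$ is \emph{irrelevant} if $(G,k)$ and $(G-e,k)$ are equivalent.

\begin{lemma}\label{lem:patch}
Given an $r$-patch, for a suitable $r=k^{\Oh(1)}$, we can find an irrelevant edge in polynomial time.
\end{lemma}
\begin{proof}
We identify a square of cells with its union, and call its concentric cycles of cells \emph{rings}. For a square $C$, choose edges entering it from the left in its $f$ middle rows. Let $v^p(C)$ be the tuple of the first $p$ of them, and put $\mu_p(C)=|\folio(C,v^p(C))|$ for $0\le p\le f$.

Let $s_0=f$ and $s_{i+1}=(k+2)s_i+4f+2(f+1)(k+f)$. A square $C$ of side $s_{i+1}$ has a concentric square $D_0$ of side $(k+2)s_i$, with $k+2$ \emph{children} of side $s_i$ along its diagonal. For each child $K$, the rows and rings join $v^p(C)$ to $v^p(K)$, by Menger's theorem. So $\mu_p(K)\le\mu_p(C)$ by~\eqref{eq:folio}. While one of these inequalities is strict, descend to that child. After a bounded number of steps we reach a square $C$ for which they are all equalities.

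Let $D_i$ be $D_0$ together with the next $i(k+f)$ rings, and put $B=D_{f+1}$. Then $(C,B)$ is a frame with one side, and $v^p(K)$ is rich for each child $K$. We show that any edge $e$ inside $D_0$ is irrelevant. Let $|X|\le k$ and suppose that $G-X$ has a model $M$ of a member of $\F$. We find one in $G-X-e$.

Choose $M$ with the fewest edges outside the rings of $B\setminus D_f$ that $X$ avoids. There are at least $f$ such rings. If the union of the trails of $M$ had $f$ edge-disjoint paths from $D_f$ to $V(G)\setminus B$, their edges leaving $D_f$ would be interlinked in the union of $M$ and these rings. Lemma~\ref{lem:omit} would then contradict the choice of $M$. Hence the numbers
\[\ell_i=\min\{|\delta(S)\cap E(M)|: D_i\subseteq S\subseteq B\}\]
satisfy $0\le\ell_0\le\dots\le\ell_f<f$. Take $i$ with $\ell_i=\ell_{i+1}$, and a set $S\supseteq D_{i+1}$ attaining this value. The edges of $M$ in $\delta(S)$ are linked to $D_i$ by edges of $M$ inside $S$.

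The children lie in disjoint bands of rows, so $X\cup\{e\}$ avoids the band of some child $K$. Any $p$ edges of $M$ in $\delta(S)$ can be joined to $v^p(K)$ through $S\setminus K$, without using $X\cup\{e\}$. Indeed, fewer than $p$ edges miss one of their paths to $D_i$, one ring of $D_{i+1}\setminus D_i$ avoided by $X$, and one of the $p$ rows leading to $v^p(K)$. Now apply Lemma~\ref{lem:replace} to the nodes mapped into $S$.
\end{proof}

For clique minors we use the following result of~\cite[Section~5]{GM13}. Let $Z$ be a vertex set in a graph with a clique minor of order at least $\frac32|Z|$. Suppose that no separation of order less than $|Z|$ has $Z$ on one side and a branch set strictly on the other. Then any disjoint pairs of vertices of $Z$ can be joined by disjoint paths.

\begin{lemma}\label{lem:clique}
Given a $K_t$-minor, for a suitable $t=k^{\Oh(1)}$, we can find an irrelevant edge in polynomial time.
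\end{lemma}
\begin{proof}
The \emph{rank} $r(A)$ is the least capacity of a superset of $A$ that misses some branch set. A set $S$ that misses a branch set meets at most $\cp(S)$ of them. We take $t$ to be ten times larger than all the polynomial bounds below. Then submodularity shows that each $A$ of rank within these bounds has a unique largest minimizer $\cl(A)$, that $\cl$ is monotone, and that enlarging $\cl(A)$ increases the rank. Ranks and closures are computed by minimum cuts.

An \emph{atom} is either a connected set $P$ with $\cp(P)=r(P)\le h^2$, or a marked vertex of rank at least $h$. An atom of the first kind has \emph{demand} $\cp(P)$. Its \emph{type} lists the folios of all tuples of $\delta(P)$, under some numbering of $\delta(P)$. Atoms of the second kind have demand $h$ and form one further type. There are boundedly many types, and the atoms can be listed in polynomial time. Put
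\[\theta(x)=\Delta^{h^2}\big(x+2\Delta(k+1)+h(h^2+\Delta)\big).\]
Start with $Q=\cl(\emptyset)$. While the union $A$ of the atoms of some type has $A\not\subseteq Q$ and $r(A)\le\theta(\cp(Q))$, replace $Q$ by $\cl(Q\cup A)$. Each type is used at most once, so $\cp(Q)=k^{\Oh(1)}$.

Let $e$ be an edge with no end in $Q$. It suffices to show that for every solution $X\ni e$ with $|X|\le k+1$ there is a smaller solution. Let $Q_0$ be the closure of $Q$ together with the ends of the edges of $X$. Take a maximum family of edge-disjoint paths in $G-X$ from $Q$ to $V(G)\setminus Q_0$, and let $U\subseteq\delta(Q)$ be their first edges. Put
\[X'=(X\cap E[Q])\cup(\delta(Q)\setminus U).\]
There is a set $Q\subseteq S\subseteq Q_0$ with $|\delta(S)\setminus X|=|U|$. If $S=Q$, then $X'\subseteq X\setminus\{e\}$. Otherwise $|\delta(Q)\setminus U|<\cp(S)-|U|=|X\cap\delta(S)|$. In both cases $|X'|<|X|$. Suppose that $G-X'$ has a model $M$ of a member of $\F$. We build one in $G-X$.

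\emph{Cutting out the branch vertices.}
Let $Y$ be the set of branch vertices outside $Q$ of rank less than $h$. Let $P$ be an inclusion-minimal minimizer for $r(Y)$. Its components are atoms, and each meets $Y$. Choose $Y\subseteq A\subseteq P$ with the fewest edges of $M$ in $\delta(A)$. These edges lie, one each, on edge-disjoint paths of $M$ from $Y$ to $\delta(P)$. In each component of $P$, the part of $M$ inside $A$, extended by the outer parts of these paths, is a model of a pattern in one of the folios. Every branch vertex outside $Q\cup A$ is an atom of the second kind. Together with the components of $P$, this gives at most $h$ atoms, none contained in $Q$.

\emph{Choosing substitutes.}
For the $i$th of these atoms, of demand $d_i$, we choose an atom $P_i$ of the same type with
\begin{equation}\label{eq:skew}
r(Q_{i-1}\cup P_i)\ge\cp(Q_{i-1})+d_i,
\end{equation}
and put $Q_i=\cl(Q_{i-1}\cup P_i)$. To see that $P_i$ exists, suppose that an atom $P'$ of this type violates~\eqref{eq:skew}. Then $P'$ is connected to $Q_{i-1}$ inside $\cl(Q_{i-1}\cup P')$, since a separate component would add at least $d_i$ to the capacity. Starting from $Q_{i-1}$, repeatedly add a neighbour lying in this closure and close again. Each step raises the capacity, so fewer than $h^2$ steps cover $P'$. Hence all violating atoms lie in the set obtained from $Q_{i-1}$ by $h^2$ rounds of adding all neighbours and closing. Its capacity is at most $\Delta^{h^2}\cp(Q_{i-1})\le\theta(\cp(Q))$. By the choice of $Q$, it does not contain all atoms of the type.

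Let $Q^*$ be the last $Q_i$. By~\eqref{eq:skew} and Menger's theorem, there are edge-disjoint paths to $\delta(Q_i)$, one from each edge of $\delta(Q_{i-1})$ and $d_i$ from $P_i$. Concatenate them. We get edge-disjoint paths in $G-X$ to distinct edges of $\delta(Q^*)$, one from each edge of $U$ and $d_i$ from each $P_i$, using no edge inside $Q$ or inside any $P_i$. No fewer than $\cp(Q^*)$ edges separate $\delta(Q^*)$ from a branch set outside $Q^*$. The branch sets outside $Q^*$ give a clique minor of order at least $t/2$ in the line graph of $G-E[Q^*]$, where we treat the edges of $\delta(Q^*)$ as pendant. By the quoted result, our paths can be joined up outside $Q^*$ in any prescribed pairs.

\emph{Reassembling.}
Realize the parts of $M$ inside $A$, and the branch vertices outside $Q\cup A$, in the substitutes. Prolong each remaining subtrail that ends in $\delta(A)$ along the inner part of its path, up to $Y$. These trails are edge-disjoint, lie in $G-X'$, and end either at a branch vertex in $Q\setminus A$ or outside $Q$. Keep only their edges in $E^+(Q)$. These edges are not in $X$, and they leave $Q$ only through $U$. Restore all the required connections by joining up paths outside $Q^*$. This is a model in $G-X$, a contradiction.
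\end{proof}

Deleting irrelevant edges exhaustively gives the following.

\begin{corollary}\label{cor:width}
In randomized polynomial time we can delete edges to get an equivalent instance with a carving decomposition of width $k^{\Oh(1)}$.
\end{corollary}

\section{Protrusions and cores}\label{sec:cores}

\subsection{Replacing protrusions}

Let $\cp(P)<8\lambda$. For each $i\le8\lambda(h+1)$, the \emph{signature} of $P$ records which lists of folios, over all tuples of $\delta(P)$, can be obtained by deleting at most $i$ edges inside $P$. There are boundedly many signatures, and they are computable in polynomial time. Label each vertex of $P$ by its mark and by the indices of its edges in $\delta(P)$. Labelled graphs are well-quasi-ordered by immersion~\cite{GM23}. So, as in~\cite[Section~7]{GPRTW}, there is a constant $c_0$ such that $G[P]$ has a labelled immersion with the same signature and at most $c_0$ vertices, taken from a fixed finite list.

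Call a set \emph{large} if it has more than $c_0$ vertices. A \emph{protrusion} is a large set of capacity less than $8\lambda$. To \emph{replace} it is to substitute this smaller immersion. Replacement increases neither degrees nor carving width.

\begin{lemma}\label{lem:protrusion}
There is a constant $c_1$ such that, among any $c_1k$ disjoint protrusions, we can find one whose replacement gives an equivalent instance.
\end{lemma}
\begin{proof}
Take $k+h+1$ of them with the same folio for the empty tuple, and replace one of these, $P_0$. In either graph, consider a solution of size at most $k$. It avoids $h$ of the others, say $P_1,\dots,P_h$. Suppose it has more than $8\lambda(h+1)$ edges inside $P_0$, and exchange these for $\bigcup_{i=0}^h\delta(P_i)$. The result is smaller, and it is still a solution. Indeed, a model has at most $h$ components, so if it meets $P_0$ then it misses some $P_i$, and its part in $P_0$ can be moved there. Thus a minimum solution of size at most $k$ has at most $8\lambda(h+1)$ edges inside $P_0$. The signature transfers it to the other graph.
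\end{proof}

\subsection{Finding cores}

\begin{lemma}\label{lem:hierarchy}
Suppose we have a carving decomposition of width at most $w$, where $w\ge\Delta$, and a set $P$ of capacity at most $4w$ with $\Oh(w)$ components. In polynomial time we can find a laminar family of well-linked sets of capacity at most $4w$, called \emph{clusters}, as follows. There are $\Oh(w)$ maximal clusters, and they partition $P$. Every cluster with more than one vertex is partitioned by its $\Oh(w)$ children. The depth is $\Oh(\log|G|)$.
\end{lemma}
\begin{proof}
A connected set of capacity $x$ can be partitioned into at most $2^{4\lambda}\max(1,x-2\lambda)$ well-linked sets of capacity at most $x$. To see this, split repeatedly along a cut violating well-linkedness. The two capacities are both less than $x$ and sum to at most $x+2\lambda$, so the bound follows by induction. Apply this to the components of $P$.

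To split a cluster, first use a node of the decomposition whose branches each contain at most half of its vertices. If its capacity exceeds $2\Delta$, also use a node that balances the ends of its boundary edges. The parts have capacity at most $4w$ and $\Oh(w)$ components in total. Partition these components into well-linked sets.
\end{proof}

Let $W=\Oh(w+\log|G|)$ be an upper bound on $k$ and on all the quantities in this lemma.

\begin{lemma}\label{lem:cores}
There is a constant $c_2$ with the following property. Suppose that a cluster contains $(NW)^{c_2}$ given disjoint clusters, called \emph{seeds}, pairwise joined by $2\lambda$ edge-disjoint paths in $G$. Then in polynomial time we can find, inside this cluster, a frame $(C,B)$ with $N$ disjoint cores such that:
\begin{enumerate}[(i)]
\item some seed is disjoint from $C$, and each core contains a cluster with at least $N$ seeds;
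\item $B$ is well-linked, $\cp(B)\le2W$, and any $f$ edges of $\delta(B)$ are linked through $B$ to each core; and
\item a cluster containing no seed is split neither by $B$ nor by a core.
\end{enumerate}
\end{lemma}
\begin{proof}
A cluster with $m$ seeds contains at least $m/(m'W^2)$ disjoint clusters with at least $m'$ seeds each, for $2\le m'\le m$: take the minimal ones, and count the children of their ancestors. The procedure below has boundedly many steps, and each loses a factor polynomial in $NW$. This determines $c_2$. We begin by passing to a subcluster that leaves a seed outside.

We use the following observation. If $C$ is well-linked, some seed is outside $C$, and $K\subseteq C$ contains a seed, then
\begin{equation}\label{eq:inward}
\text{any set of at most $\lambda$ edges of $\delta(C)$ is linked to $K$ through $C$.}
\end{equation}
Otherwise Menger's theorem and well-linkedness give a set between $K$ and $C$ of capacity less than $2\lambda$, which separates two seeds.

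Let $C$ be a well-linked set containing a cluster with many seeds. In this cluster take many disjoint clusters, each with many seeds, and none incident with $\delta(C)$. Fix one of them, $K_0$. For the others, write $K\prec K'$ if $K$ separates $K'$ from $K_0$ in $G[C]$. This is a forest order. So there are many maximal elements or there is a long chain.

\emph{Many maximal elements.}
Add to each maximal $K$ the components of $G[C]-K$ that miss $K_0$. The enlarged sets are disjoint, so one of them, $C'$, is not incident with $\delta(C)$. Since $\delta(C')\subseteq\delta(K)$, it is well-linked and has capacity at most $W$. Also, $C\setminus C'$ is connected. Repeat the construction with $C'$. Unless a long chain appears, $2f$ repetitions give a frame $(C,B)$ with one side. Its layers are the successive differences, and its rails come from~\eqref{eq:inward}.

For $p\le f$, let $\mu_p(C)$ be the least size of the folio of a $p$-tuple of $\delta(C)$. Take $N$ disjoint clusters $K\subseteq B$, each with many seeds. By~\eqref{eq:folio} and~\eqref{eq:inward}, $\mu_p(K)\le\mu_p(C)$. If equality always holds, these clusters are cores. Otherwise restart from a cluster $K$ with a strict inequality. This happens boundedly often.

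\emph{A long chain $K_1\prec K_2\prec\cdots$.}
Let $Y_a$ consist of $K_a$ and the vertices it separates from $K_0$ in $G[C]$. Let $Y'_a$ be the component of $G[C]-K_a$ containing $K_{a+1}$. For $a\le b$, define the \emph{slice} $I(a,b)=Y_a\setminus Y'_b$. Pass to a long interval of indices whose slices are not incident with $\delta(C)$. Then the boundary of $I(a,b)$ consists of \emph{left} edges at $K_a$ and \emph{right} edges at $K_b$.

At most one pair $K_a,K_{a+1}$ is separated in $G[C]$ by fewer than $\lambda$ edges, as two such cuts would enclose a seed in a set of capacity less than $2\lambda$. Pass to a long interval away from this pair. Now every slice has at least $\lambda$ left and $\lambda$ right edges. It is well-linked, by Lemma~\ref{lem:contract} applied to the clusters $K_a$ in it.

For $p+q\le f$, let $\mu_{p,q}(I)$ be the least size of the folio of a tuple with $p$ left and $q$ right edges. By~\eqref{eq:folio} and~\eqref{eq:inward} these numbers do not increase in a subslice. The slices $I(a,b)$ and $I(a+2f,b-2f)$ form a frame with two sides, with clusters of the chain as layers. Take $N$ long disjoint subslices of the inner slice. They are central. If they all have the same numbers $\mu_{p,q}$ as $I(a,b)$, they are cores. Otherwise repeat inside one with a smaller number, which again happens boundedly often.

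Properties (i) and (ii) follow from the construction and~\eqref{eq:inward}. For (iii), a cluster without seeds is connected, and lies inside or outside each cluster used in the construction.
\end{proof}

\section{Finding an avoidable core}\label{sec:test}

In this section some disjoint clusters without seeds are \emph{frozen}, and $(C,B)$ is a frame with $N$ cores from Lemma~\ref{lem:cores}. We assume that some solution of size at most $k$ avoids all frozen clusters. A set is \emph{avoidable} if some such solution avoids it too.

\begin{proposition}\label{prop:test}
For a suitable $N=W^{\Oh(1)}$, a randomized polynomial-time algorithm selects a core that is avoidable, except with exponentially small probability.
\end{proposition}

Let $H$ be obtained by identifying $V(G)\setminus B$ to a vertex $z$ and contracting each frozen cluster in $B$. This graph is connected. In this section all vertex sets are subsets of $V(H)\setminus\{z\}$, which we still call $B$. By Lemma~\ref{lem:cores}(i), every set containing a core has capacity at least $2\lambda=4R$. For a function $\varphi$ on $V(H)$, put $\var(\varphi)=\sum_{uv\in E(H)}|\varphi(u)-\varphi(v)|$.

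For the analysis, fix a smallest solution $X$ that avoids the frozen clusters. A core is \emph{intact} if $X$ avoids it. At most $k$ cores are not intact, and we will have $N>k$.

\subsection{Territories}

\begin{lemma}\label{lem:territories}
Let $\kappa=25R+6$. There are disjoint sets $V_1,\dots,V_s$ covering all intact cores, with the following properties.
\begin{enumerate}[(a)]
\item If $S\supseteq V_j$, then $\cp(S)\ge\cp(V_j)$. In case of equality we call $S$ \emph{tight}, and then $S$ is avoidable.
\item For every $A$ we have $\sum_j\cp(V_j\cap A)\le\kappa\,\cp(A)$.
\item Let $S_j\supseteq V_j$ for all $j$, and let $\sigma=\sum_j(\cp(S_j)-\cp(V_j))$. Then some function $\varphi\ge0$ satisfies $\varphi(z)=0$, $\var(\varphi)\le\kappa\sigma$, and $\varphi(v)\ge|\{j:v\in S_j\}|-5$ for all $v$.
\end{enumerate}
\end{lemma}
\begin{proof}
Contract the intact cores in $H-z-X$, and group them into classes of $R$-edge-connectivity. Let $Z_j\subseteq B$ be the union of the $j$th class. Write $c(S)=|\delta(S)\setminus X|$. Let $V_j^*$ minimize $c$ among the supersets of $Z_j$.

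For $S\supseteq Z_j$, some $c(V_j^*)$ edges of $\delta(S)\setminus X$ are linked to $Z_j$ in $H[S]-X$. By Lemma~\ref{lem:contract}, the Absorption Lemma applies to them. The minimality of $X$ gives
\begin{equation}\label{eq:key}
c(S)\ge c(V_j^*)+|X\cap E[S]|\qquad\text{for all }S\supseteq Z_j,
\end{equation}
and $S$ is avoidable in case of equality. Taking $S=V_j^*\cup A$ gives $|X\cap E[A]|\le c(A)$, that is,
\begin{equation}\label{eq:Xlinked}
|X\cap E^+(A)|\le\cp(A)\qquad\text{for all }A.
\end{equation}

\emph{Cheapest covers.}
Suppose sets $U_j$ cover the intact cores, and $c'$ is a cut function. A \emph{cheapest cover} consists of sets $T_j\subseteq U_j$ that cover the intact cores, minimize $\sum c'(T_j)$, and then minimize $\sum|T_j|$. By posimodularity the $T_j$ are disjoint. If sets $T'_j\subseteq U_j\cap A$ cover the part of the intact cores inside $A$, then
\begin{equation}\label{eq:mix}
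\sum_jc'(T_j\cap A)\le\sum_jc'(T'_j)+2c'(A).
\end{equation}
Indeed, $\sum c'(T_j)\le\sum c'(T_j\setminus A)+\sum c'(T'_j)$ by minimality, and $\sum c'(T_j\cap A)+\sum c'(T_j\setminus A)\le\sum c'(T_j)+2c'(A)$ by disjointness.

Let $V_j^0\subseteq V_j^*$ be a cheapest cover for $c$. For $S\supseteq V_j^0$, submodularity and~\eqref{eq:key} give
\[c(S)\ge c(S\cap V_j^*)+c(S\cup V_j^*)-c(V_j^*)\ge c(V_j^0)+|X\cap E[S]|.\]
Therefore
\begin{equation}\label{eq:slack}
\cp(S)\ge\cp(V_j^0)+|(X\cap E^+(S))\setminus\delta(V_j^0)|.
\end{equation}
Both $T=V_j^*$ and $T=V_j^0$ minimize $c$ among their supersets. By submodularity they satisfy $c(T\cap A)\le c(A)$ for all $A$.

Let $U_j$ be the largest superset of $V_j^0$ with $\cp(U_j)=\cp(V_j^0)$. Then~\eqref{eq:key} is an equality for $U_j\cup V_j^*$, so $U_j$ is avoidable. We define $V_j\subseteq U_j$ as a cheapest cover for $\cp$.

\emph{Proof of (a).}
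We have $\cp(S)\ge\cp(S\cap U_j)+\cp(S\cup U_j)-\cp(U_j)\ge\cp(V_j)$. Equality forces $S\subseteq U_j$.

We also note that tight sets for three different indices have empty intersection. They may replace their $V_j$ in the cover at no cost. Any one of them may then be replaced by its difference with the other two, so this difference has at least the same capacity. By~\eqref{eq:triple} the intersection has capacity $0$, and $H$ is connected.

\emph{Proof of (b).}
Let $I$ be the set of indices $j$ with $Z_j\cap A\ne\emptyset$. Lemma~\ref{lem:GH} gives disjoint sets $B_j\supseteq Z_j$, $j\in I$, partitioning $B$ if $I\ne\emptyset$, with at most $R|I|$ edges outside $X$ between them. At most $\cp(A)$ cores are split by $A$. So for all but $\cp(A)$ indices in $I$, the set $B_j\cap A$ contains a core. By~\eqref{eq:Xlinked},
\[4R(|I|-\cp(A))\le\sum_{j\in I}\cp(B_j\cap A)\le3\cp(A)+2R|I|.\]
Hence $|I|\le3\cp(A)$. The sets $V_j^*\cap B_j\cap A$ cover the intact cores inside $A$, and their $c$-values sum to at most $\sum c(B_j\cap A)\le(6R+1)\cp(A)$. Now~\eqref{eq:mix} and~\eqref{eq:Xlinked} give $\sum\cp(V_j^0\cap A)\le(6R+5)\cp(A)$. A second use of~\eqref{eq:mix} gives (b).

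\emph{Proof of (c).}
Now let $I$ be the set of indices for which $S_j$ is not tight, so $|I|\le\sigma$. The other indices contribute at most $2$ to the count at any vertex. If $I=\emptyset$, take $\varphi=0$. Otherwise put $T_j=S_j\cup U_j$ for $j\in I$. By submodularity, as in (a),
\begin{equation}\label{eq:budget}
\sum_{j\in I}\big(\cp(T_j)-\cp(V_j^0)\big)\le\sigma.
\end{equation}
Take the partition $(B_j)_{j\in I}$ of $B$ given by Lemma~\ref{lem:GH}. Let $y_j$ count the edges outside $X$ between $B_j$ and the other parts. Since $c(V_j^*\cap B_j)\ge c(V_j^*)$, we have $c(V_j^0\setminus B_j)\le c(V_j^*\setminus B_j)\le2y_j$. Move each $V_j^0\setminus B_j$ into $B_j$. Now $V_j^0\subseteq B_j$, and at most $5R\sigma$ edges outside $X$ join different parts.

An index $j$ is \emph{foreign} at $v$ if $v\in T_j\setminus B_j$. Let $n(v)$ count the foreign indices at $v$, and put $\varphi(v)=\max(0,n(v)-2)$. This function has the required lower bound. Obtain $T'_j$ from $T_j$ by removing the vertices $v\notin B_j$ with $n(v)\ge2$. Then $T'_j\supseteq V_j^0$, so the decrease $\sum\cp(T_j)-\sum\cp(T'_j)$ is at most $\sigma$, by~\eqref{eq:slack} and~\eqref{eq:budget}.

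Consider the contribution of an edge $uv$ to this decrease, where $n(u)\ge n(v)$. If $n(u)\le1$, the contribution is $0=|\varphi(u)-\varphi(v)|$. Let $n(u)\ge2$. If $uv$ lies inside a part or ends at $z$, its foreign indices contribute at least $n(u)-n(v)$ before the change. After the change they contribute $1$ if $n(v)=1$, and $0$ otherwise. So the edge contributes at least $|\varphi(u)-\varphi(v)|$ to the decrease.

If $uv$ joins two parts, it lies in at least $n(u)-n(v)-1$ boundaries before the change and in at most $4$ after it. So it contributes at least $|\varphi(u)-\varphi(v)|-5$. If such an edge is in $X$, some foreign index $j$ at $u$ belongs to neither of the two parts, and the edge is counted in~\eqref{eq:slack} for $T_j$. So there are at most $5R\sigma+\sigma$ edges of this last kind. Altogether $\var(\varphi)\le\sigma+5(5R+1)\sigma=\kappa\sigma$.
\end{proof}

\subsection{Cuts labelled by subspaces}

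Let $\xi_j=(1,j,\dots,j^{d-1})\in\QQ^d$ for $j\le s$. Any $d$ of these vectors are independent. For subspaces put $\dist(Q,Q')=\dim(Q+Q')-\dim(Q\cap Q')$. Let $b=\sum_j\cp(V_j)$.

\begin{lemma}\label{lem:subspace}
There is a constant $d$, depending only on $\kappa$, with the following property. Assign a subspace $Q_v\subseteq\QQ^d$ to each vertex of $H$, with $Q_z=0$ and $\xi_j\in Q_v$ for $v\in V_j$. Then
\[\sum_{uv\in E(H)}\dist(Q_u,Q_v)\ge b.\]
In case of equality, every set $D$ with $\bigcap_{v\in D}Q_v\ne0$ lies in a tight set.
\end{lemma}
\begin{proof}
We embed the subspaces into $\ell_1$ with small expansion, and pay for the expansion with Lemma~\ref{lem:territories}(c). Let $\beta>0$ be small in terms of $\kappa$. Put $r_0=\lceil e^{1/\beta}\rceil$ and $d=\lceil2r_0/\beta\rceil$. In this proof the constants in $\Oh(\cdot)$ are absolute. Let $\Xi_J$ be the span of $\{\xi_j:j\in J\}$. Call $Q$ \emph{sparse} if $Q\subseteq\Xi_J$ for some $J$ with $|J|\le50$. The least such $J$ is its \emph{support}.

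\emph{The embedding.}
We use the principal partition of a supermodular function, see~\cite{Fuji}. For $\dim Q\le r_0$ and $a\in[\beta,1]$, let
\[\psi_a(Q)=\max_J\big(\dim(Q\cap\Xi_J)-a|J|\big).\]
Maximizers have at most $d/2$ elements, and the supermodular inequality holds for any two sets of that size. So there is a largest maximizer $J_a(Q)$. It shrinks as $a$ grows. It grows with $Q$, because for $Q\subseteq Q'$ the difference $\dim(Q'\cap\Xi_J)-\dim(Q\cap\Xi_J)$ grows with $J$. It contains every $j$ with $\xi_j\in Q$. Moreover, $\psi_a(Q)=\int_a^1|J_{a'}(Q)|\,da'$.

Let $g_j(Q)$ be the length of $\{a\in[\beta,1]:j\in J_a(Q)\}$, so that $\sum_jg_j(Q)=\psi_\beta(Q)$. Put $\alpha(r)=\max(0,1-\beta\ln r)$, with $\alpha(0)=1$, and define
\[F_j(Q)=\alpha(\dim Q)\,g_j(Q)\quad(j\ge1),\qquad F_0(Q)=\dim Q-\sum_{j\ge1}F_j(Q).\]
For $\dim Q\ge r_0$ we take $F_j(Q)=0$ for $j\ge1$. Suppose $Q$ grows from dimension $r$ to $r+1$. The $g_j$ do not decrease, and their sum grows by at most $1$, so $F_0$ does not decrease. The other coordinates decrease in total by at most $r(\alpha(r)-\alpha(r+1))\le\beta$. So $F$ moves by at most $1+2\beta$ in the $\ell_1$-norm.

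For sparse $Q$ we change the definition. We let $a$ range over $(0,1]$, maximize over subsets of the support, and omit the factor $\alpha$. Then $F_0(Q)=0$, the positive coordinates form the support, and $F$ is monotone on sparse subspaces. The change moves $F(Q)$ by $\Oh(\beta)$. Passing through $Q\cap Q'$, and using that distinct subspaces are at distance at least $1$, we obtain
\begin{equation}\label{eq:lip}
\|F(Q)-F(Q')\|_1\le(1+\Oh(\beta))\,\dist(Q,Q'),\quad\text{with factor $1$ if both are sparse.}
\end{equation}

Let $\tail(Q)$ be $\dim Q$ minus the sum of the five largest $F_j(Q)$, $j\ge1$. Clearly $\tail(Q)\ge\dim Q-5$. If $Q$ is not sparse, then $\tail(Q)\ge\frac12$. To check this we may assume $\dim Q\le5$. Then $J=J_{1/10}(Q)$ has at most $50$ elements, so
\[\sum_{j\in J}g_j(Q)\le\psi_{1/10}(Q)+\tfrac1{10}|J|=\dim(Q\cap\Xi_J)\le\dim Q-1,\]
while $g_j(Q)\le\frac1{10}$ for $j\notin J$.

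If $\xi_j\in Q$, then $F_j(Q)=1$ for sparse $Q$, and $F_j(Q)\ge1-\beta-\beta\ln\dim Q$ otherwise. In both cases
\begin{equation}\label{eq:own}
1-F_j(Q)\le\Oh(\beta)\,\tail(Q).
\end{equation}

\emph{Paying for the errors.}
Define $x(v)$ as $F(Q_v)$, with the $j$th coordinate raised to $1$ if $v\in V_j$. Put $\sigma=\sum_{j\ge0}\var(x_j)-b$. For $a\in(0,1]$ and $j\ge1$, the level set $\{x_j\ge a\}$ contains $V_j$. Integrating (a) over $a$ gives $\sigma\ge\var(x_0)\ge0$. Integrate the functions from (c) over $a$, and add $x_0$. We get a function $\Psi$ with
\[\Psi(z)=0,\qquad\Psi(v)\ge\tail(Q_v),\qquad\var(\Psi)\le\kappa\sigma.\]

Raising coordinates increases the $\ell_1$-length of an edge only if it lies in some $\delta(V_j)$. By~\eqref{eq:own}, the increase is at most $\Oh(\beta)$ times the value of $\Psi$ at its end in $V_j$. Applying (b) to the level sets of $\Psi$ bounds the total increase by $\Oh(\beta)\kappa\var(\Psi)=\Oh(\beta\kappa^2\sigma)$.

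Some level set $A=\{\Psi\ge a\}$ with $0<a\le\frac12$ has $\cp(A)\le2\kappa\sigma$. Outside $A$, all $Q_v$ are sparse and have dimension at most $5$. Suppose we reset $x$ on $A$, making $x_0$ zero and each other $x_j$ the indicator of $V_j$. By (a), the total variation is still at least $b$. By (b), the edges of $E^+(A)$ now contribute at most $(\kappa+5)\cp(A)$. So before the reset they contributed at most $\sigma+(\kappa+5)\cp(A)=\Oh(\kappa^2\sigma)$. These are the only edges on which~\eqref{eq:lip} has an error. For small $\beta$ we conclude that
\[\sum_{uv}\dist(Q_u,Q_v)\ge b+\sigma-\Oh(\beta\kappa^2\sigma)\ge b+\sigma/2.\]

In case of equality $\sigma=0$. Then $\Psi=0$, all $Q_v$ are sparse, and all sets $\{x_j>0\}$, $j\ge1$, are tight. A nonzero vector of $\bigcap_{v\in D}Q_v$ has a unique expression by at most $50$ of the $\xi_j$. Any index $j$ occurring in it lies in the support of every $Q_v$, $v\in D$. So $D\subseteq\{x_j>0\}$.
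\end{proof}

\subsection{The algebraic test}

We use linear network coding~\cite{KM} with matrix coefficients, and the following characterization of full noncommutative rank. The rectangular case follows from the square case by adding rows of new variables.

\begin{theorem}[\cite{FR,DM}]\label{thm:nc}
Let $A_0,\dots,A_r$ be rational $p\times q$ matrices, $p\le q$. Suppose that $\dim\sum_i\mathcal UA_i\ge\dim\mathcal U$ for every space $\mathcal U$ of row vectors of length $p$. Then for every $m\ge q$ the matrix $\sum_iA_i\otimes Y_i$ has rank $pm$ for generic $m\times m$ matrices $Y_i$.
\end{theorem}

Since a generic $Y_0$ is invertible, we may take $Y_0$ to be the identity.

Replace each edge of $H$ by $d$ arcs in each direction, and let $m$ be $d$ times the number of arcs. For each core $K$ add a \emph{probe} $p_K$, which is regarded as leaving every vertex of $K$. Whenever an arc $a$ enters a vertex other than $z$, and an arc or probe $e$ leaves it, take an $m\times m$ matrix $Y_{ea}$. A \emph{signal} assigns an $m\times d$ matrix $y_e$ to each arc and probe, subject to the equations
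\begin{equation}\label{eq:net}
y_e=\sum_aY_{ea}\,y_a\qquad\text{for all $e$ not leaving $z$.}
\end{equation}
For generic $Y$, a signal is determined by its \emph{input} $x$, the matrix obtained by stacking $y_a$ over the arcs leaving $z$. Then $y_{p_K}=L_Kx$ for an $m\times md\,\cp(B)$ matrix $L_K$. A signal is \emph{admissible} if $y_a\xi_j=0$ for each $j$ and each arc $a$ entering $V_j$ from outside.

\begin{lemma}\label{lem:onto}
Let $D$ be a core that is not avoidable. For generic $Y$, every $m\times d$ matrix equals $y_{p_D}$ for some admissible signal.
\end{lemma}
\begin{proof}
Consider the linear system in the unknowns $y_a$, for the arcs $a$, that consists of the equations~\eqref{eq:net} for arcs, the admissibility equations, and an equation prescribing $\sum_aY_{p_Da}y_a$. We show that it has full row rank. With scalar $Y_{ea}$ its matrix is $A_0+\sum Y_{ea}A_{ea}$. Up to sign, $A_{ea}$ is a $d\times d$ identity block in the rows of $e$ and the columns of $a$. It suffices to verify the hypothesis of Theorem~\ref{thm:nc}.

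A row vector consists of $u_e\in\QQ^d$ for each arc $e$ and for $e=p_D$, and a scalar $\gamma_a$ for each arc $a$ entering some $V_j$. Here $u_e=0$ if $e$ leaves $z$. The matrix $A_0$ maps it to $(u_a+\gamma_a\xi_j)_a$, where the second term is present only for arcs entering $V_j$.

Given a space $\mathcal U$ of row vectors, let $P_v\subseteq\QQ^d$ be spanned by the components $u_e$ of its members, over all $e$ leaving $v$. Let $Q_v=P_v+\QQ\xi_j$ for $v\in V_j$, and $Q_v=P_v$ elsewhere. The image $\mathcal V=\mathcal UA_0+\sum\mathcal UA_{ea}$ contains $\mathcal P=\bigoplus_{a=(v,w)}P_w$. Let $\mathcal U_0$ consist of the members of $\mathcal U$ that $A_0$ maps into $\mathcal P$. Then
\[\dim\mathcal V-\dim\mathcal U\ge\dim\mathcal P-\dim\mathcal U_0.\]

We bound $\dim\mathcal U_0$ component by component. The probe contributes at most $\dim\bigcap_{v\in D}Q_v$. An arc $(v,w)$ that enters no $V_j$ from outside contributes at most $\dim(P_v\cap P_w)$. For such an arc,
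\[\dim P_w-\dim(P_v\cap P_w)\ge\dim(Q_v+Q_w)-\dim Q_v.\]
An arc $(v,w)$ entering $V_j$ contributes at most $\dim(P_v\cap Q_w)$, plus $1$ if $\xi_j\in P_w$. Subtracting this from $\dim P_w$ leaves
\[\dim Q_w-1-\dim(P_v\cap Q_w)\ge\dim(Q_v+Q_w)-\dim Q_v-1.\]
There are $db$ arcs of the second kind. Summing over all arcs gives
\[\dim\mathcal V-\dim\mathcal U\ge d\Big(\sum_{vw\in E(H)}\dist(Q_v,Q_w)-b\Big)-\dim\bigcap_{v\in D}Q_v.\]
By Lemma~\ref{lem:subspace}, the bracket is a nonnegative integer. If it is positive, the right side is nonnegative. If it is zero, the intersection is zero, since tight sets are avoidable.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:test}]
Let $q=k+2\kappa W+1$ and $N=(2dW)^dq+1$. Give the cores Vandermonde row vectors $\nu_K\in\QQ^q$, any $q$ of which are independent. The algorithm fills the matrices $Y_{ea}$ with random integers of polynomial bit length and computes
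\[T_K=L_K^{\otimes d}\otimes\nu_K.\]
Each $T_K$ has $m^d$ rows and at most $(2mdW)^dq$ columns. So there is a nontrivial dependency $\sum_K\eta_KT_K=0$, with row vectors $\eta_K$. The algorithm returns a core $D$ with $\eta_D\ne0$. It makes no use of $X$ or of the sets $V_j$.

By the Schwartz--Zippel lemma, except with exponentially small probability, the conclusion of Lemma~\ref{lem:onto} holds for all cores that are not avoidable. We may likewise assume that~\eqref{eq:net} determines all arcs from the input, and the arcs inside each $V_j$ from the arcs entering $V_j$. The determinants needed for this equal $1$ at $Y=0$, so they are nonzero polynomials. It follows that every admissible input $x$ satisfies $L_Kx\xi_j=0$ for every core $K\subseteq V_j$.

Suppose that $D$ is not avoidable. Take any $w_1,\dots,w_d\in\QQ^m$, and let $e_1,\dots,e_d$ be the standard basis of $\QQ^d$. Choose admissible inputs $x_i$ with $L_Dx_i=w_ie_i^{\mathsf T}$, and put
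\[\tau=\sum_{\pi}\operatorname{sgn}(\pi)\;x_1e_{\pi(1)}\otimes\dots\otimes x_de_{\pi(d)},\]
where $\pi$ ranges over the permutations of $\{1,\dots,d\}$. Then $L_D^{\otimes d}\tau=w_1\otimes\dots\otimes w_d$. For a core $K\subseteq V_j$, each entry of $L_K^{\otimes d}\tau$ is a $d\times d$ determinant whose rows are all orthogonal to $\xi_j$, so it is zero.

A core that lies in no $V_j$ is either not intact or contains an edge of some $\delta(V_j)$. By (b) with $A=B$, there are fewer than $q$ such cores. Choose $\nu$ orthogonal to $\nu_K$ for all of them other than $D$, with $\nu_D\nu=1$. Applying the dependency to $\tau\otimes\nu$ gives $\eta_D(w_1\otimes\dots\otimes w_d)=0$. As the $w_i$ were arbitrary, $\eta_D=0$, a contradiction.
\end{proof}

\section{Polynomial kernel}\label{sec:kernel}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We use the following consequence of Lemma~\ref{lem:GH} twice. Contract some disjoint large clusters and group them into classes of $2\lambda$-edge-connectivity. If there are $s$ classes, then we can find at least $s/2$ disjoint protrusions, each containing one of the clusters. Clusters in one class are joined by $2\lambda$ edge-disjoint paths in the contracted graph. To have these paths in $G$ too, we construct all clusters to be $2\lambda$-well-linked, which only changes the constants in Lemma~\ref{lem:hierarchy}, and apply Lemma~\ref{lem:contract}.

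\emph{Freezing.}
Reduce the degrees as in Section~\ref{sec:prelim}, and let $n$ be the resulting number of vertices. Apply Corollary~\ref{cor:width}. Whenever we find $c_1k$ disjoint protrusions, we apply Lemma~\ref{lem:protrusion}, unfreeze everything, and restart from Corollary~\ref{cor:width}. This happens at most $n$ times. Any $c_0+1$ components form a protrusion, so we may assume that $G$ has $\Oh(k)$ components. Apply Lemma~\ref{lem:hierarchy} to $V(G)$. We have $W=k^{\Oh(1)}+\Oh(\log n)$.

We maintain disjoint frozen clusters, initially none. The invariant is that a YES-instance has a solution of size at most $k$ avoiding all of them. Consider the minimal large clusters that are not contained in a frozen cluster. Suppose their number exceeds a suitable polynomial in $W$. Either they give $c_1k$ disjoint protrusions, or many of them lie in one class and one maximal cluster. In the latter case use these as seeds in Lemma~\ref{lem:cores}, and apply Proposition~\ref{prop:test}. Freeze a seed inside the selected core, in place of the frozen clusters that it contains. The invariant is preserved with high probability. No cluster is frozen twice, so the process ends after polynomially many steps.

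At the end, only $W^{\Oh(1)}$ large clusters are not contained in a frozen cluster. Hence $V(G)$ is partitioned into $W^{\Oh(1)}$ clusters, each of which is frozen or has at most $c_0$ vertices. Declare the edges inside frozen clusters undeletable.

\emph{Shrinking the frozen sets.}
Let $P$ be a frozen set with more than a suitable $W^{\Oh(1)}$ vertices. We show how to replace its interior by an immersion with fewer vertices, without changing which sets of deletable edges are solutions. This increases neither degrees, nor the width, nor $\cp(P)$, so it can be repeated.

If $P$ contains a protrusion, replacing it does the job, as all its folios are preserved. So we may assume that $G[P]$ has $\Oh(w)$ components. Apply Lemma~\ref{lem:hierarchy} to $P$, and consider its minimal large clusters. If they form more than $2W$ classes, then one of the resulting protrusions contains no vertex of $P$ incident with $\delta(P)$. Its intersection with $P$ is a protrusion.

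Otherwise many of them can serve as seeds. Lemma~\ref{lem:cores} gives a frame $(C,B)$ inside $P$ with two cores $K$ and $K'$. A second application gives a frame $(C',B')$ inside $K'$. Obtain $G'$ by deleting $B'$. If $(C',B')$ has two sides, also replace each traversal of $B'$ by one of its rails with a single edge. Then $G'$ is an immersion of $G$.

Any set $U$ of at most $f$ edges of $\delta(B)$ is still linked to $K$ inside $B$ in $G'$. Indeed, delete fewer than $|U|$ edges. Each side of $(C',B')$ keeps an uncut layer, and if there are two sides then an uncut rail joins these layers. Some path of the original linkage from $U$ to $K$ contains no deleted edge. Either it misses $B'$, or its parts before and after its visits to $B'$ both meet these layers.

Now let $X$ avoid $P$, and suppose that $G-X$ has a model of a member of $\F$. Choose it with the fewest edges in $\delta(B)$. As $B$ is well-linked, Lemma~\ref{lem:omit}, applied to the union of the model and $G[B]$, shows that there are fewer than $f$ such edges. Apply Lemma~\ref{lem:replace} to the nodes mapped into $B$, using the trails of $G$ that correspond to the linkages in $G'$. We get a model in $G'-X$, as required.

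\emph{The output.}
We have reached an annotated instance with $W^{\Oh(1)}$ vertices and edges. If $k\ge\sqrt{\log n}$, this is $k^{\Oh(1)}$. Otherwise we try all $W^{\Oh(k)}=n^{\Oh(1)}$ sets of at most $k$ deletable edges and output a trivial instance. A wrong freezing step can only destroy solutions. If a randomized subroutine fails to produce an output, we return a NO-instance. Polynomially many repetitions in Theorem~\ref{thm:flat}, and polynomial bit length in Proposition~\ref{prop:test}, give the stated error bound.
\end{proof}

\begin{proposition}\label{prop:hard}
Let $t\ge5$. \textsc{Edge Multiway Cut} with $r$ terminals and budget $k$ reduces in polynomial time to \textsc{$\{K_t\}$-Immersion Deletion} with budget $ktr$. In particular, the latter problem is NP-hard~\cite{DJPSY}.
\end{proposition}
\begin{proof}
Replace each edge by $tr$ parallel edges. Then replace each nonterminal vertex by a subcubic gadget: one path for each incident edge, with that edge attached to it, and one edge between every two of these paths. Attach $t-2$ new vertices to each terminal, each by $ktr+t$ parallel edges.

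The copies of the edges of a multiway cut form a solution, since afterwards each component has at most $t-1$ vertices of degree above $3$. Conversely, after deleting a solution of size at most $ktr$, no two terminals are joined by $t-1$ edge-disjoint paths. Otherwise they and the $t-2$ vertices attached to one of them would be the branch vertices of a $K_t$. By Lemma~\ref{lem:GH}, some partition separates the terminals and cuts fewer than $(k+1)tr$ edges.

Move each gadget entirely into a part containing one of its paths, or into any part if no path is uncut. An incident edge can become cut only if its path was cut, or lay wholly in another part. In each case we save a private edge of the gadget. So the cut does not grow, and it now gives a multiway cut with at most $k$ original edges.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
For the algorithm, try all sets of at most $k$ deletable edges of the compressed instance. For the kernel, recall that the annotated problem is in NP. So it reduces in polynomial time to \FID{} when that problem is NP-hard. Proposition~\ref{prop:hard} covers $\F=\{K_t\}$.
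\end{proof}

\section{Conclusions}\label{sec:conc}

We have shown that edge deletion to any immersion-closed class can be compressed to size polynomial in $k$, with no assumption on the planarity, degrees, or connectivity of the forbidden graphs. Three questions remain.

First, can the algorithm be made deterministic? Randomness is used only to find a wall and to choose the matrices in Section~\ref{sec:test}.

Second, do the immersion obstructions of the class of YES-instances with budget $k$ have size $k^{\Oh(1)}$? For the families they treat, Giannopoulou et al.~\cite{GPRTW} derive a linear bound from their kernel. Our compression makes edges undeletable, so it does not give such a bound.

Third, we do not know whether the exponent of the kernel has to depend on $\F$.

\end{document}
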